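\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\NN{{\mathbb N}}
\def\ZZ{{\mathbb Z}}
\def\TT{{\mathbb T}}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\Sp{\operatorname{Sp}}
\def\End{\operatorname{End}}
\def\vep{\varepsilon}
\def\fa{{\mathfrak a}}
\def\cA{{\mathcal A}}
\def\cG{{\mathcal G}}
\def\cT{{\mathcal T}}
\def\cY{{\mathcal Y}}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Stability of the Lyapunov exponents under additive noise]
{Stability of the Lyapunov exponents of conservative systems under additive noise}
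\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Lyapunov exponents of a smooth volume-preserving diffeomorphism of a torus are the limits of the exponents of its perturbations by small additive noise. This holds for every such diffeomorphism in dimension two, and for every totally ergodic one in any dimension. The same is true for incompressible flows as the molecular diffusivity goes to zero. The method also gives stability for arbitrary bounded cocycles, including Schr\"odinger cocycles, under Bernoulli noise.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\part{Lyapunov exponents and small noise}

\section{Introduction}

\subsection*{Stochastic stability}
By the theorem of Oseledets, a diffeomorphism $f$ that preserves a volume $m$ has Lyapunov exponents $\lambda_1(x)\ge\dots\ge\lambda_q(x)$ at almost every point. These numbers are fragile. For instance, Bochi~\cite{Boc} showed that on surfaces they can be made to vanish by a $C^1$-small perturbation, unless $f$ is Anosov. One would like to know that they are at least stable under small \emph{random} errors, since that is what makes them observable.

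Kifer~\cite{Kif} found that some restriction on the noise is needed. Young~\cite{You}, and then Ledrappier and Young~\cite{LY}, proved stability when the noise spreads the tangent directions in an absolutely continuous way, with suitable bounds on the densities. Froyland, Gonz\'alez-Tokman and Quas~\cite{FGQ} treated non-invertible matrices, again with absolutely continuous noise on the matrices themselves.

The simplest kind of noise does not satisfy these hypotheses. Let $f$ act on the torus $\TT^q$, and consider
\begin{equation}\label{eq_map}
x_{n+1}=f(x_n)+\vep\xi_n,
\end{equation}
where the $\xi_n$ are independent and, say, Gaussian. Translations have trivial derivative, and so the direction of a tangent vector at time $n+1$ is completely determined by the point and the direction at time $n$. The same degeneracy occurs for a particle that is carried by an incompressible flow and subject to molecular diffusion.

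Additive noise is the setting in which Lian and Stenlund~\cite{LS} and Blumenthal, Xue and Young~\cite{BXY} obtained lower bounds for Lyapunov exponents, the latter for the standard map. Subadditivity shows that the top exponent of \eqref{eq_map} cannot exceed that of $f$ in the limit $\vep\to0$. The problem is whether it can be smaller. It cannot if the Oseledets splitting is dominated but, to our knowledge, the general question has remained open.

\subsection*{Stability theorem}
Here is the two-dimensional case of our answer. Let $x_0$ be uniformly distributed, and let the $\xi_n$ be independent of $x_0$ and of each other, with a common law that has a density and satisfies $\EE\log^+|\xi_0|<\infty$. Write
$$
\lambda_1^\vep=\lim_n\frac1n\,\EE\log\|Df(x_{n-1})\cdots Df(x_0)\|.
$$

\begin{main}\label{t_A}
For every area-preserving $C^\infty$ diffeomorphism $f$ of $\TT^2$,
$$
\lim_{\vep\to0}\lambda_1^\vep=\int\lambda_1(x)\,dm(x).
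$$
\end{main}

No ergodicity, hyperbolicity or non-degeneracy is assumed. By Pesin's formula~\cite{Pes}, the right-hand side is the metric entropy of $f$. Thus the entropy of the standard map, at every value of the parameter, is the zero-noise limit of the exponents of its additive perturbations. Higher dimensions, flows and singular noise are covered by the statements in Section~\ref{s_statement}.

\subsection*{Margulis functions}
Our strategy comes from the proof by Avila, Eskin and Viana~\cite{AEV} that the exponents of an i.i.d.\ matrix product vary continuously with its law. (See \cite{Bar,BSTV} for recent quantitative versions of their theorem.) The top exponent can only drop if the perturbed system spends a definite fraction of the time close to a subspace of slowly growing vectors, which they call the equator. They exclude this by means of an \emph{additive Margulis function}: a function $\Psi$ whose expected value decreases by a definite amount on one part of the space, and increases very little on the other. Their $\Psi$ is built from logarithms of distances and is cut off near the equator. Since the equator is not invariant under the perturbation, they work with self-couplings of the perturbed walk.

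We borrow all three devices: the additive drift inequality, the cut-off, and the self-couplings. In our situation the unperturbed system is deterministic, the equator depends only measurably on the point, and the repulsion is not uniform. We deal with this by placing the cut-off at a small power of $\vep$, and by observing the walk at intervals of length $K\log(1/\vep)$, with $K$ large. Blocks of logarithmic length were used before in this subject, notably in \cite{FGQ}. It then suffices to construct finitely many coupled trajectories that meet again, and whose derivatives differ by \emph{some} power of $\vep$. The power may be arbitrarily large, and the probability of the event arbitrarily small, as long as neither depends on $\vep$.

The second half of the proof shows that this much randomness is present wherever it is needed. Finite differences of the coupled derivatives generate a field of matrix algebras. We prove that for totally ergodic systems this field is constant, by an argument in the spirit of the classical theory of infinitesimal holonomy. The problem then splits into blocks on which the noise is non-degenerate.

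\subsection*{Further perspectives}
We obtain no rate of convergence. Invariance of the volume under the noisy dynamics is used throughout, and so dissipative systems are not covered. We also do not know whether Theorem~\ref{t_A} holds when the translations $\xi_n$ take finitely many values, since in that case distinct trajectories cannot usually be made to meet again.

\section{Statement of main results}\label{s_statement}

Let $m$ be the Haar measure of $\TT^q$. Smooth means $C^\infty$. We consider two models, in both of which $x_0$ has law $m$ and is independent of the noise.

\emph{Maps.} Here $f$ is a smooth volume-preserving diffeomorphism of $\TT^q$, the points $x_n$ are given by \eqref{eq_map} with $\xi_n$ as in Theorem~\ref{t_A}, and $g_n=Df(x_n)$.

\emph{Flows.} Here $v(t,x)$ is a smooth divergence-free vector field on $\TT^q$, of period $1$ in $t$, and $f$ is its time-one map. The perturbation is
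\begin{equation}\label{eq_flow}
dx_t=v(t,x_t)\,dt+\vep\,dW_t,
\end{equation}
where $W$ is a standard Brownian motion. The derivative of the stochastic flow solves $\dot G=D_xv(t,x_t)G$, and $g_n$ is the transition matrix of this equation from time $n$ to time $n+1$.

Let $G_n=g_{n-1}\cdots g_0$, and let $s_j$ denote the $j$th largest singular value. Define
\begin{equation}\label{eq_exponents}
\lambda_j^\vep=\lim_n\frac1n\,\EE\log s_j(G_n)
\quad\text{and}\quad
\lambda_j=\int\lambda_j(x)\,dm(x).
\end{equation}

\begin{main}\label{t_B}
In either model, $\lambda_j^\vep\to\lambda_j$ as $\vep\to0$ for every $j$, provided that one of the following holds:
\begin{enumerate}
\item[(a)] $q=2$;
\item[(b)] $f$ is totally ergodic, that is, $f^k$ is ergodic for every $k\ge1$;
\item[(c)] $f$ (respectively, $v$) is real-analytic, and the matrices $Df(x)$ generate a Zariski-dense subgroup of $\SL(q,\RR)$. If $f$ (respectively, $v$) is symplectic, one may replace $\SL(q,\RR)$ with $\Sp(q,\RR)$.
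\end{enumerate}
\end{main}

Theorem~\ref{t_A} is contained in case (a). Case (b) applies to every ergodic autonomous flow after a rescaling of time, because all but countably many of its time-$t$ maps are totally ergodic. For $q\ge4$ some hypothesis is necessary:

\begin{example}
Let $f_0$ be a smooth area-preserving diffeomorphism of $\TT^2$ whose top exponent $\chi(x)$ is not almost everywhere constant (Przytycki~\cite{Prz}). Take $f=f_0\times f_0$, with standard Gaussian noise. Each factor is an ergodic Markov chain, and so both blocks of $G_n$ grow almost surely at the same rate. By Theorem~\ref{t_A}, $\lambda_1^\vep\to\int\chi\,dm$. This is strictly smaller than $\lambda_1=\iint\max\{\chi(x),\chi(x')\}\,dm\,dm$.
\end{example}

When the noise acts on the matrices, as in \cite{You,LY,FGQ}, our method needs no density at all.

\begin{main}\label{t_C}
Let $f$ be an invertible measure-preserving transformation of a standard probability space $(X,m)$, and let $A:X\to\GL(d,\RR)$ be measurable with $A$ and $A^{-1}$ bounded. Let $g_n=A(f^nx_0)+\vep\xi_n$, where the $\xi_n$ are bounded i.i.d.\ real matrices independent of $x_0$. Then every $\lambda_j^\vep$ converges to the averaged exponent $\lambda_j$ of the cocycle $A$, provided that either
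\begin{enumerate}
\item[(a)] the law of $\xi_0$ is not carried by an affine hyperplane, or
\item[(b)] $A(x)=\begin{pmatrix}E-V(x)&-1\\1&0\end{pmatrix}$ and $\xi_n=\begin{pmatrix}\omega_n&0\\0&0\end{pmatrix}$, with $\omega_0$ non-constant.
\end{enumerate}
\end{main}

Case (a) includes matrices with independent $\pm1$ entries. Case (b) says that the Lyapunov exponent of a Schr\"odinger operator with any bounded ergodic potential is stable under weak Anderson--Bernoulli disorder, at every energy. For quasi-periodic $V$ these are the mixed cocycles of Cai, Duarte and Klein~\cite{CDK}.

The sum $\lambda_1+\dots+\lambda_l$ is the top exponent of the $l$th exterior power, and the same goes for the $\lambda_j^\vep$. So we will only study top exponents, but we allow for cocycles other than $Df$. Sections~\ref{s_equator} and~\ref{s_Margulis} contain an abstract criterion for stability. In Section~\ref{s_couplings} we explain how to check it using couplings, and we deduce Theorem~\ref{t_C}. Sections~\ref{s_jets} to~\ref{s_two} prove Theorem~\ref{t_B}.

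\part{A criterion for stability}

\section{The equator}\label{s_equator}

\subsection{Random perturbations}
Let $(X,m,f)$ be as in Theorem~\ref{t_C}, and let $V$ be a real or complex Euclidean space of dimension $d$. Let $A:X\to\GL(V)$ be measurable with $\|A^{\pm1}\|\le B$, where $B\ge2$. Write $A^n(x)=A(f^{n-1}x)\cdots A(x)$, and denote by $\lambda_j(x)$ the exponents of this cocycle.

A \emph{random perturbation} of $(f,A)$ assigns to each small $\vep>0$ a Markov kernel that produces a pair $(g_n,x_{n+1})\in\GL(V)\times X$ from the point $x_n$. We denote by $\PP_x$ the law of the resulting chain when $x_0=x$, and put $\PP=\int\PP_x\,dm(x)$. We require that
\begin{itemize}
\item[(P1)] $m$ is stationary for $(x_n)$, and $\|g_n^{\pm1}\|\le B$;
\item[(P2)] there is $c>0$ such that, with $\PP$-probability tending to $1$ as $\vep\to0$,
$$
\|g_n-A(f^nx_0)\|\le\vep^c\quad\text{for all }0\le n\le c\log(1/\vep).
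$$
\end{itemize}
Define $G_n$, $\lambda_1^\vep$ and $\lambda_1$ as in \eqref{eq_exponents}. It is no restriction to let $\vep$ run over a sequence.

For $R\in\NN$, let $X_R$ be the set of points $x$ such that
\begin{equation}\label{eq_escape}
\PP_x\big(\|G_nu\|\ge\vep^R\|G_n\|\big)\ge\frac1R
\end{equation}
for all $\vep<1/R$, all $n\ge R$ and all unit vectors $u$. These sets increase with $R$. They are measurable, because the left-hand side is upper semi-continuous in $u$, so that a countable dense set of vectors suffices. We call $x$ an \emph{escape point} if it belongs to some $X_R$.

\begin{theorem}\label{t_criterion}
If almost every $x$ with $\lambda_1(x)>\lambda_d(x)$ is an escape point, then $\lambda_1^\vep\to\lambda_1$ as $\vep\to0$.
\end{theorem}

\subsection{Repulsion on logarithmic time scales}
Put $\beta=\log B$, $a=c/(5\beta)$ and $N=\lfloor a\log(1/\vep)\rfloor$. Define
$$
\phi(x,u)=\frac1N\log\frac{\|A^N(x)u\|}{\|u\|}
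\quad\text{and}\quad
\phi^*(x)=\max_u\phi(x,u).
$$
Both functions take values in $[-\beta,\beta]$. We think of the set where $\phi\le\phi^*-\delta$ as a neighborhood of the equator. The next result says that, with high probability, no direction moves appreciably towards it.

\begin{proposition}\label{p_repeller}
Fix $K\in\NN$ and $\theta>0$. Let $\cG$ be the event that
\begin{equation}\label{eq_good}
\phi(x_0,u)-\theta\le\frac1{KN}\log\|G_{KN}u\|\le\phi(x_{KN},G_{KN}u)+\theta
\end{equation}
for all unit vectors $u$. Then $\PP(\cG)\to1$ as $\vep\to0$. Moreover, $\limsup\lambda_1^\vep\le\lambda_1$.
\end{proposition}

\begin{proof}
By the choice of $a$, we have $2N\le c\log(1/\vep)$ and $NB^{4N}\vep^c\to0$. So, on the event in (P2) and for small $\vep$,
$$
\|G_n-A^n(x_0)\|\le nB^{n-1}\vep^c\le\tfrac12B^{-n}\quad\text{for }n\le2N.
$$
It follows that
\begin{equation}\label{eq_shadow}
\big|\log\|G_nu\|-\log\|A^n(x_0)u\|\big|\le\log2
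\quad\text{for }n\le2N\text{ and }u\ne0.
\end{equation}
In particular, $\lambda_1^\vep\le N^{-1}\EE\log\|G_N\|\le\int\phi^*\,dm+o(1)$, which tends to $\lambda_1$.

For almost every $x$, let $u=\sum u_i$ be the decomposition along the Oseledets splitting, and let $\chi_i$ be the corresponding exponents. The growth is uniform on each Oseledets subspace and the angles between them are subexponential (see \cite[Chapter~4]{LLE}). Hence
$$
\log\|A^n(x)u\|=\max_i\big(n\chi_i+\log\|u_i\|\big)+o(n),
$$
uniformly in $u\neq0$. The maximum is a convex function of $n$. Therefore
\begin{equation}\label{eq_convex}
\frac1N\log\frac{\|A^{2N}(x)u\|}{\|A^N(x)u\|}\ge\phi(x,u)-o(1),
\end{equation}
uniformly in $u$.

Write $\phi_j=\phi(x_{jN},G_{jN}u)$ and $\theta'=\theta/(K+1)$. By stationarity, we may apply \eqref{eq_shadow} and \eqref{eq_convex} to the chain started at each of the times $0,N,\dots,KN$. Thus, with probability tending to $1$,
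$$
\Big|\frac1N\log\frac{\|G_{(j+1)N}u\|}{\|G_{jN}u\|}-\phi_j\Big|\le\theta'
\quad\text{and}\quad
\phi_{j+1}\ge\phi_j-\theta'
$$
for all $u$ and all $0\le j<K$. The second inequality gives $\phi_0-K\theta'\le\phi_j\le\phi_K+K\theta'$. Averaging the first one over $j$, we get \eqref{eq_good}.
\end{proof}

\section{A Margulis function}\label{s_Margulis}

Consider the function $\Psi=\beta-\phi$, which takes values in $[0,2\beta]$, and the Markov operator
$$
\cT\Psi(x,u)=\EE_x\,\Psi(x_{KN},G_{KN}u).
$$

\begin{remark}
If $d=2$ then, up to a function of $x$ and a bounded error, $N\Psi$ equals $-\log\max\{\alpha,s_2/s_1\}$. Here $s_1\ge s_2$ are the singular values of $A^N(x)$, and $\alpha$ is the angle between $u$ and its most contracted direction. So $\Psi$ is an analogue of the stabilized functions of \cite{AEV}.
\end{remark}

Fix $\delta\in(0,1)$, $R\in\NN$, an integer $K\ge4R/(a\delta)$, and $\theta>0$. Let
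$$
\cA=\{(x,u):x\in X_R\text{ and }\phi(x,u)\le\phi^*(x)-\delta\}
\quad\text{and}\quad
e(x)=\PP_x(\cG^c).
$$
Proposition~\ref{p_repeller} says that $\int e\,dm\to0$ as $\vep\to0$.

\begin{proposition}\label{p_drift}
For every small $\vep$, every $x$ and every $u\ne0$,
$$
\cT\Psi(x,u)\le\Psi(x,u)-\frac{\delta}{2R}\,1_\cA(x,u)+2\theta+3\beta e(x).
$$
\end{proposition}

\begin{proof}
Take $\|u\|=1$, and keep the notation $\phi_j$. On $\cG$ we have $\phi_K\ge\phi_0-2\theta$, and in any case $\phi_K\ge\phi_0-2\beta$. This gives the claim outside $\cA$.

Now let $(x,u)\in\cA$, and let $\mathcal E$ be the event $\|G_{KN}u\|\ge\vep^R\|G_{KN}\|$. It has probability at least $1/R$, by \eqref{eq_escape}. On $\cG$, the first inequality in \eqref{eq_good}, applied to a vector that maximizes $\phi(x,\cdot)$, gives $\log\|G_{KN}\|\ge KN(\phi^*(x)-\theta)$. So on $\cG\cap\mathcal E$ the second inequality yields
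$$
\phi_K\ge\phi^*(x)-2\theta-\frac{R\log(1/\vep)}{KN}
\ge\phi^*(x)-2\theta-\frac\delta2\ge\phi_0+\frac\delta2-2\theta .
$$
Altogether, $\phi_K-\phi_0\ge(\delta/2)1_{\mathcal E}-2\theta-3\beta1_{\cG^c}$. Take expectations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_criterion}]
Given $\delta$, choose $R$ such that the set of $x\notin X_R$ with $\lambda_1(x)>\lambda_d(x)$ has measure less than $\delta$. Then choose $K$ as above, and let $\theta>0$. Define
$$
D_\vep=\{x\notin X_R:\phi(x,u)\le\phi^*(x)-\delta\text{ for some }u\}.
$$
At almost every point with $\lambda_1(x)=\lambda_d(x)$ we have $\sup_u(\phi^*-\phi)\to0$. Hence $m(D_\vep)<\delta$ for small $\vep$.

Fix a unit vector $u_0$, and let $\zeta_j$ be the law of $(x_{jKN},G_{jKN}u_0)$ under $\PP$. Its marginal on $X$ is $m$, and $\int\cT\Psi\,d\zeta_j=\int\Psi\,d\zeta_{j+1}$. Since $\Psi$ is bounded, summing Proposition~\ref{p_drift} over $j$ gives
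\begin{equation}\label{eq_occupation}
\limsup_{J}\frac1J\sum_{j<J}\zeta_j(\cA)\le\frac{2R}{\delta}\Big(2\theta+3\beta\int e\,dm\Big).
\end{equation}
By the Markov property and the first inequality in \eqref{eq_good},
$$
\frac1{KN}\,\EE\log\frac{\|G_{(j+1)KN}u_0\|}{\|G_{jKN}u_0\|}
\ge\int\phi\,d\zeta_j-\theta-2\beta\int e\,dm .
$$
Moreover, $\int\phi^*\,dm\ge\lambda_1$ by subadditivity, and so
$$
\int\phi\,d\zeta_j\ge\lambda_1-\delta-2\beta\big(\zeta_j(\cA)+m(D_\vep)\big).
$$
Average over $j<J$, let $J\to\infty$ using \eqref{eq_occupation}, and then let $\vep\to0$:
$$
\liminf_{\vep\to0}\lambda_1^\vep\ge\lambda_1-(1+2\beta)\delta-\theta-\frac{8\beta R}{\delta}\,\theta .
$$
Finally, let $\theta\to0$ and then $\delta\to0$. The opposite inequality is in Proposition~\ref{p_repeller}.
\end{proof}

\section{Couplings}\label{s_couplings}

\subsection{Escape through self-coupling}
A subspace $Q\subset\End(V)$ is \emph{transitive} if $Qu=V$ for every $u\ne0$. A subalgebra containing the identity is transitive exactly when it has no invariant subspace other than $\{0\}$ and $V$. We write $QQ'$ for the span of all products of an element of $Q$ by an element of $Q'$.

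Let $Z_1,\dots,Z_s$ span $Q$. We say that $Q$ is \emph{realized at $x$ in time $n$} if for every $\theta>0$ there are $r,k\in\NN$ and $p>0$ with the following property. For every small $\vep$ there is a coupling of $r$ copies of the first $n$ steps of the chain, each with law $\PP_x$, such that with probability at least $p$
\begin{itemize}
\item[(R1)] the endpoints $x_n^{(1)},\dots,x_n^{(r)}$ coincide, and
\item[(R2)] each $Z_j$ is within $\theta$ of a linear combination of $G_n^{(1)},\dots,G_n^{(r)}$ whose coefficients are bounded by $\vep^{-k}$.
\end{itemize}
This does not depend on the choice of the spanning set.

\begin{lemma}\label{l_escape}
If a transitive subspace is realized at $x$, then $x$ is an escape point.
\end{lemma}

\begin{proof}
By transitivity and compactness, there is $\theta>0$ such that $\max_j|\ell(Z_ju)|\ge2\theta$ for all unit vectors $u$ and unit covectors $\ell$. Take the corresponding coupling. Then (R2) implies
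$$
\max_i|\ell(G_n^{(i)}u)|\ge\theta\vep^k/r\quad\text{for all such $u$ and $\ell$.}
$$
Extend the coupling to any time $n'\ge n$, giving all the copies the same continuation when (R1) holds, and independent continuations otherwise. Each copy still has law $\PP_x$. When (R1) holds, $G_{n'}^{(i)}=G'G_n^{(i)}$ for a common matrix $G'$. There is a unit covector $\ell$ such that $\|G'w\|\ge\|G'\|\,|\ell(w)|$ for all $w$. Thus, given $u$, with probability at least $p$ some copy satisfies
$$
\|G_{n'}^{(i)}u\|\ge\frac{\theta\vep^k}{rB^n}\,\|G_{n'}^{(i)}\|.
$$
So this inequality has $\PP_x$-probability at least $p/r$, which gives \eqref{eq_escape} for large $R$.
\end{proof}

\subsection{Singular noise}

\begin{proof}[Proof of Theorem~\ref{t_C}]
Fix $l$. The matrices $\Lambda^lg_n$, with $x_n=f^nx_0$, form a random perturbation of $(f,\Lambda^lA)$. Choose $\eta_0,\dots,\eta_s$ in the support of the law of $\xi_0$, with the same affine hull as that support. Let $S(x)$ be spanned by $\Lambda^lA(x)$ and the derivatives of $\Lambda^l$ at $A(x)$ in the directions $\eta_i-\eta_0$. We claim that
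$$
Q_n(x)=S(f^{n-1}x)\cdots S(x)
$$
is realized at $x$ in time $n$.

Take independent copies $\xi_j^i$ of $\xi_0$, for $0\le j<n$ and $0\le i\le s$. Each word $(i_0,\dots,i_{n-1})$ defines a copy of the chain, which uses $\xi_j^{i_j}$ at time $j$. Condition (R1) is automatic. With positive probability, independent of $\vep$, every $\xi_j^i$ is as close as we wish to $\eta_i$. Then, for small $\vep$, the matrices
$$
\Lambda^l\big(A(f^jx)+\vep\xi_j^0\big)
\quad\text{and}\quad
\vep^{-1}\Big[\Lambda^l\big(A(f^jx)+\vep\xi_j^i\big)-\Lambda^l\big(A(f^jx)+\vep\xi_j^0\big)\Big]
$$
are as close as we wish to the generators of $S(f^jx)$. Multiplying over $j$ and expanding, we get (R2).

In case (a), $S(x)=\Lambda^lA(x)\,\mathfrak s$, where $\mathfrak s$ is spanned by the identity and the image of $\mathfrak{gl}(d,\RR)$ under the derived representation. The space $\mathfrak s$ is normalized by $\Lambda^l\GL(d,\RR)$, and so $Q_n(x)=\Lambda^lA^n(x)\,\mathfrak s^n$. For large $n$, the space $\mathfrak s^n$ is the algebra generated by $\mathfrak s$. It is transitive, since $\Lambda^l\RR^d$ is irreducible.

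In case (b), only $l=1$ matters. In terms of the matrix units, $S(x)$ is spanned by $e_{11}$ and $J=e_{21}-e_{12}$. So $Q_2(x)$ contains $e_{11}$, $e_{11}J=-e_{12}$, $Je_{11}=e_{21}$ and $J^2=-I$, which span all matrices.

In both cases, Lemma~\ref{l_escape} and Theorem~\ref{t_criterion} complete the proof.
\end{proof}

\part{Additive noise}

\section{Differentiating the noise}\label{s_jets}

\subsection{A common notation for maps and flows}
We return to the two models of Section~\ref{s_statement}, now with an arbitrary smooth cocycle. Trajectories are lifted to $\RR^q$.

For maps, let $A:\TT^q\to\GL(V)$ be smooth. Put $\cY=\RR^q$, $P=A$, $y^x=x$ and $y_n=x_n$. Every $h\in\cY$ is called a \emph{test vector}.

For flows, let $C(t,x)\in\End(V)$ be smooth and periodic. Put $\cY=C^0([0,1],\RR^q)$. For $y\in\cY$, let $P(y)$ be the value at $t=1$ of the solution of $\dot G=C(t,y(t))G$ with $G(0)=I$. Let $y^x$ be the trajectory of $v$ that starts at $x$, and let $y_n(t)=x_{n+t}$. The \emph{test vectors} are the smooth $h\in\cY$ with compact support in $(0,1)$.

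In both cases $P$ is smooth, with bounded derivatives of each order, and we take
$$
A(x)=P(y^x)\quad\text{and}\quad g_n=P(y_n).
$$
The derivative cocycle and its exterior powers are of this form.

This is a random perturbation. Indeed, (P1) is clear. The moment condition gives $\log(1/\vep)\,\PP(|\xi_0|>\vep^{-1/2})\to0$, and the same holds for the oscillation of $W$ over a unit interval. So, by Gronwall's inequality, there is a constant $L$ such that, with probability tending to $1$,
$$
\|y_n-y^{f^nx_0}\|\le L^{n+1}\vep^{1/2}\quad\text{for all }n\le\log(1/\vep).
$$
Since $P$ is Lipschitz, (P2) follows for small $c$.

Define $S(x)\subset\End(V)$ to be the span of the values at $x$ of the smooth maps
\begin{equation}\label{eq_jets}
Z(x)=D^kP(y^x)[h_1,\dots,h_k],\qquad k\ge0,\quad h_i\text{ test vectors}.
\end{equation}
In particular, $A(x)\in S(x)$.

\begin{lemma}\label{l_derivatives}
All partial derivatives at $x$ of the maps \eqref{eq_jets} belong to $S(x)$. If the data are real-analytic, then $S(x)$ does not depend on $x$.
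\end{lemma}

\begin{proof}
For flows, $D^kP(y)[h_1,\dots,h_k]$ is a finite sum of iterated integrals, and so it is continuous under bounded almost everywhere convergence of the $h_i$. Hence, in both models, \eqref{eq_jets} belongs to $S(x)$ for arbitrary $h_i\in\cY$. Now the first claim follows from the chain rule. In the analytic case each $Z$ is analytic, and so a linear functional that vanishes on $S(x)$ must vanish on all the values of $Z$.
\end{proof}

\subsection{A field of algebras}
Define
$$
Q_n(x)=S(f^{n-1}x)\cdots S(x)
\quad\text{and}\quad
\fa_n(x)=A^n(x)^{-1}Q_n(x).
$$
The spaces $\fa_n(x)$ contain $I$ and increase with $n$. Let $\fa(x)$ be their union.

\begin{lemma}\label{l_algebra}
We have $\dim\fa(x)\ge\dim\fa(fx)$ for every $x$. For almost every $x$, the space $\fa(x)$ is an algebra and $\fa(fx)=A(x)\fa(x)A(x)^{-1}$.
\end{lemma}

\begin{proof}
Letting $k\to\infty$ in the identity $Q_{n+k}(x)=Q_k(f^nx)Q_n(x)$, we get
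\begin{equation}\label{eq_recursion}
\fa(x)=\big[A^n(x)^{-1}\fa(f^nx)A^n(x)\big]\,\fa_n(x).
\end{equation}
As $I\in\fa_n(x)$, the space in brackets is contained in $\fa(x)$. This proves the first claim. Since $m$ is invariant, $\dim\fa$ is then constant along almost every orbit. On such an orbit the space in brackets equals $\fa(x)$, and \eqref{eq_recursion} becomes $\fa(x)=\fa(x)\fa_n(x)$ for every $n$.
\end{proof}

\begin{proposition}\label{p_realized}
For almost every $x$ and every large $n$, the space $A^n(x)\fa(x)$ is realized at $x$ in time $n$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l_algebra}, $A^{n+1}(x)\fa(x)=Q_n(fx)A(x)$ for almost every $x$ and large $n$. We show that the latter space is realized in time $n+1$, for any $x$ and $n$.

Let $\mu$ be the law of the trajectory $y$ that starts at $x$, up to time $n+1$. A \emph{shift} is a sequence $h=(h^1,\dots,h^n)$ of test vectors. For $t>0$, the trajectory $y+th$ is obtained by adding $th^j$ to $y_j$ for $j=1,\dots,n$. This changes neither $y_0$ nor the endpoint $x_{n+1}$. Let $\mu_h$ be the law of $y-\vep\tau h$. We claim that
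\begin{equation}\label{eq_TV}
\lim_{\tau\to0}\limsup_{\vep\to0}\|\mu_h-\mu\|_{TV}=0 .
\end{equation}

For flows, $\mu_h$ is the law of the solution of \eqref{eq_flow} with the drift changed by $O(\vep\tau)$. By Girsanov's theorem, its entropy relative to $\mu$ is $O(\tau^2)$, and \eqref{eq_TV} follows from Pinsker's inequality. For maps, the variables $z_j=(x_j-f^jx)/\vep$ satisfy $z_{j+1}=F_j^\vep(z_j)+\xi_j$, where $F_j^\vep(z)\to Df(f^jx)z$ as $\vep\to0$. Translations are continuous in $L^1$, and so the transition density from each $z$ converges in $L^1$. Hence so does the joint density of $(z_1,\dots,z_{n+1})$. In these variables the shift is a translation by $-\tau h$, and \eqref{eq_TV} follows from continuity of translations once more.

The space $Q_n(fx)A(x)$ is spanned by finitely many products
\begin{equation}\label{eq_products}
Z_n(f^nx)\cdots Z_1(fx)A(x),
\end{equation}
with each $Z_j$ of the form \eqref{eq_jets}. The factor $Z_j(f^jx)$ is the limit of the divided differences
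$$
t^{-k}\sum_{I\subset\{1,\dots,k\}}(-1)^{k-|I|}\,P\Big(y_j+t\sum_{i\in I}h_i\Big)
$$
as $t\to0$ and $y_j\to y^{f^jx}$. Expanding the products, we find a finite set $H$ of shifts such that each matrix \eqref{eq_products} is the limit of a linear combination of the $G_{n+1}(y+th)$, $h\in H$, with coefficients bounded by a fixed power of $1/t$. The limit is taken as $t\to0$ and $y$ tends to the deterministic trajectory.

By \eqref{eq_TV}, we may fix $\tau>0$ such that the measures $\mu$ and $\mu_h$, $h\in H$, have a common lower bound $\mu'$ of mass at least $3/4$, for all small $\vep$. The image of $\mu'$ under $y\mapsto y+\vep\tau h$ is bounded by $\mu$. So the image of $\mu'$ under $y\mapsto(y+\vep\tau h)_{h\in H}$ can be completed to a coupling of copies of $\mu$. On the part that comes from $\mu'$, condition (R1) holds. Since $\mu'\le\mu$, and $\mu$ concentrates at the deterministic trajectory as $\vep\to0$, condition (R2) also holds on a subset of mass at least $1/2$.
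\end{proof}

\section{Invariant subspaces}\label{s_subspaces}

\subsection{The algebra is constant}

\begin{proposition}\label{p_constant}
Suppose that $f$ is totally ergodic, or that the data are real-analytic. Let $T=A(0)$. There is an algebra $\fa$, normalized by $T$, such that $\fa(x)=\fa$ for almost every $x$, and $P(y)\in T\fa$ for every $y\in\cY$.
\end{proposition}

\begin{proof}
Let $D=\max_x\dim\fa(x)$, let $U_n=\{x:\dim Q_n(x)=D\}$, and let $U=\bigcup_nU_n$. The space $Q_n(x)$ is spanned by the values of a family of smooth maps, and so $U_n$ is open. By Lemma~\ref{l_derivatives}, the first derivatives of these maps also lie in $Q_n(x)$. Near a point of $U_n$, choose $D$ of the maps that form a basis. The partial derivatives of their exterior product are proportional to that product. Hence $Q_n$ is locally constant on $U_n$.

In a ball contained in $U_n$, take a point $x$ at which $\fa(x)$ is an algebra. For any $x'$ in the ball, $A^n(x')\in Q_n(x)=A^n(x)\fa(x)$. Therefore
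$$
\fa(x')=A^n(x')^{-1}A^n(x)\fa(x)=\fa(x).
$$
So $\fa(\cdot)$ is constant on each connected component of $U$.

We claim that some component has full measure. In the analytic case $U=\TT^q$, by Lemma~\ref{l_derivatives}. In the totally ergodic case, let $U'$ be any component. Lemma~\ref{l_algebra} gives $f^{-1}(U)\subset U$. By recurrence, the connected set $f^{-k}(U')$ meets $U'$ for some $k\ge1$, and so it is contained in $U'$. Since $f^k$ is ergodic, $m(U')=1$.

Let $\fa$ be the value on this component. By Lemma~\ref{l_algebra} and continuity, for \emph{every} $x$ the matrix $A(x)$ normalizes $\fa$, and $A(x)^{-1}S(x)\subset\fa$. In particular, $A^{-1}\partial_iA\in\fa$. Solving this linear equation along segments, we find that $A(x)\in T\fa$. That completes the proof for maps.

For flows, let $A_t(x)$ be the solution at time $t$ along $y^x$. Then
$$
DP(y^x)[h]=A(x)\int_0^1A_t(x)^{-1}\,D_xC(t,y^x(t))[h(t)]\,A_t(x)\,dt .
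$$
As $h$ is arbitrary, $A_t(x)^{-1}\partial_iC(t,y^x(t))A_t(x)\in\fa$ for all $t\in[0,1]$ and all $x$. The same formula on $[0,t]$ now gives $A_t^{-1}\partial_iA_t\in\fa$, and so $A_t(x)\in A_t(0)\fa$. Since $x\mapsto y^x(t)$ is onto, $A_t(0)^{-1}\partial_iC(t,z)A_t(0)\in\fa$ for every $z$. Integrating in $z$,
$$
A_t(0)^{-1}\big[C(t,y(t))-C(t,y^0(t))\big]A_t(0)\in\fa
$$
for any path $y$. If $G(t)$ is the solution along $y$, this is the coefficient of the linear equation satisfied by $A_t(0)^{-1}G(t)$. Hence $T^{-1}P(y)\in\fa$.
\end{proof}

\subsection{Reduction to transitive blocks}
From now until the end of the section, $V$ is complex. Complexification does not change the exponents.

\begin{lemma}\label{l_flag}
There are $k\ge1$ and a flag $\{0\}=V_0\subset\dots\subset V_s=V$, invariant under $\fa$ and $T^k$, such that $\fa$ acts transitively on each $V_i/V_{i-1}$.
\end{lemma}

\begin{proof}
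Take a composition series of the $\fa$-module $V$. The $\fa$-invariant flags with the same dimensions form a non-empty projective variety, and all of them are composition series, by the Jordan--H\"older theorem. Let $\Gamma$ be the identity component of the Zariski closure of $\{T^n:n\in\ZZ\}$. It is commutative, contains some $T^k$, and normalizes $\fa$. Borel's theorem \cite[Theorem~10.4]{Bor} states that a connected solvable group acting on a non-empty complete variety has a fixed point. Take a flag fixed by $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_B}, cases \textup{(b)} and \textup{(c)}]
Let $A=\Lambda^lDf$, and assume (b). By Proposition~\ref{p_constant}, every product of $k$ matrices $P(y)$ lies in $T^k\fa$, and so preserves the flag in Lemma~\ref{l_flag}. The chain observed at multiples of $k$ thus induces on each $V_i/V_{i-1}$ a random perturbation of the cocycle over $f^k$ induced by $A^k$. Denote the top exponents of these by $k\lambda^{\vep,i}$ and $k\lambda^i$, respectively.

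Apply Proposition~\ref{p_realized} with $n$ a multiple of $k$. All the matrices involved preserve the flag, and passing to $V_i/V_{i-1}$ is linear. So a transitive subspace of $\End(V_i/V_{i-1})$ is realized at almost every point. By Lemma~\ref{l_escape} and Theorem~\ref{t_criterion}, $\lambda^{\vep,i}\to\lambda^i$.

Clearly $\lambda_1^\vep\ge\lambda^{\vep,i}$ for every $i$. The top exponent of a block-triangular cocycle over an ergodic system is the largest of the top exponents of its diagonal blocks (see \cite[Chapter~4]{LLE}). As $f^k$ is ergodic, $\lambda_1=\max_i\lambda^i$. Therefore $\liminf\lambda_1^\vep\ge\lambda_1$, and Proposition~\ref{p_repeller} gives convergence.

Now assume (c). In the symplectic case it suffices to take $l\le q/2$. We then replace $\Lambda^l\CC^q$ with the span of the isotropic decomposable $l$-vectors, on which the norm of $\Lambda^lg$ is attained for every real symplectic $g$. In both cases $V$ is an irreducible representation of a connected algebraic group, in which the $Df(x)$ generate a Zariski-dense subgroup. The image of this subgroup consists of invertible elements of $\bigcup_jT^j\fa$. So it has a subgroup of finite index that preserves the flag in Lemma~\ref{l_flag}. Subgroups of finite index are still Zariski-dense, and thus the flag is trivial. This means that $\fa$ is transitive, and we conclude from Proposition~\ref{p_realized}, Lemma~\ref{l_escape} and Theorem~\ref{t_criterion}.
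\end{proof}

\section{Dimension two and conclusion}\label{s_two}

Now let $q=2$, $V=\RR^2$ and $A=Df$, with no assumption of ergodicity. The idea is that curvature of the invariant manifolds converts noise in the position into noise in the direction.

We use the following facts from Pesin theory \cite{Pes,PS,LY85}. Almost every $x$ with $\lambda_1(x)>0$ has an unstable manifold $W^u(x)$, which is an injectively immersed smooth curve tangent to the Oseledets direction $E^u(x)$. If $Y$ is a set of such points, invariant up to measure zero, then for almost every $x\in Y$ almost every point of $W^u(x)$, with respect to arc length, belongs to $Y$. This is the Hopf argument combined with absolute continuity. The same statements hold for $W^s$ and $E^s$.

\begin{proposition}\label{p_dichotomy}
At least one of the following holds:
\begin{enumerate}
\item[(i)] $\fa(x)$ is transitive for almost every $x$ with $\lambda_1(x)>0$;
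\item[(ii)] $f$ is homotopic to a hyperbolic automorphism, of spectral radius $\sigma>1$, and in some fixed basis every $Df(x)$ is upper triangular, with diagonal entries of constant moduli $\sigma$ and $\sigma^{-1}$ in some order.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that (i) fails. By Lemma~\ref{l_algebra}, there is an invariant set of positive measure on which $\lambda_1(x)>0$ and the algebra $\fa(x)$ has an invariant line. Moreover, $Df(x)$ maps the invariant lines of $\fa(x)$ to those of $\fa(fx)$.

Let $\Delta(x)$ be the angle between $E^u(x)$ and the nearest invariant line. If $E^s(x)$ is not invariant then some other line is, and its iterates approach $E^u(f^nx)$. Thus $\Delta(f^nx)\to0$ and, by recurrence, $\Delta(x)=0$ for almost every such $x$. So there is an invariant set $Y$ of positive measure, and $*\in\{s,u\}$, such that $\fa(x)$ preserves $E^*(x)$ for $x\in Y$.

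By Lemma~\ref{l_derivatives}, $Df(x)^{-1}\partial_iDf(x)\in\fa(x)$. Hence $D^2f(x)[w,w]$ is parallel to $Df(x)w$ for a unit vector $w\in E^*(x)$. Let $\kappa(x)\ge0$ be the curvature of $W^*(x)$ at $x$, and let $\kappa(x)\nu$ be the curvature vector. Since $|\det Df|=1$,
$$
\kappa(fx)=\frac{\big|\det\big(Df(x)w,\ D^2f(x)[w,w]+\kappa(x)Df(x)\nu\big)\big|}{\|Df(x)w\|^3}
=\frac{\kappa(x)}{\|Df(x)w\|^3}.
$$
If $\kappa(x)>0$ then $\kappa(f^nx)$ tends to $0$ or to $\infty$. By recurrence, $\kappa=0$ almost everywhere on $Y$. It follows from the facts recalled above that $W^*(x)$ is straight for almost every $x\in Y$. Alternative (ii) is unchanged when $f$ is replaced with $f^{-1}$, and so we may suppose that $*=u$.

Take a typical $x\in Y$ and a compact segment $\gamma\subset W^u(x)$. Every $f^n(\gamma)$ is a straight segment. Almost every point of $\gamma$ has a positive exponent along $\gamma$, and so the length of $f^n(\gamma)$ grows exponentially. Write a lift of $f$ as $M+p$, with $M\in\GL(2,\ZZ)$ and $p$ periodic. Let $w_n$ be the vector that joins the endpoints of the lift of $f^n(\gamma)$. Then
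$$
w_{n+1}=Mw_n+O(1).
$$
Since $|w_n|$ grows exponentially, $M$ has spectral radius $\sigma>1$, and so it is hyperbolic. The component of $w_n$ along the contracting eigendirection is bounded. Therefore the direction of $w_n$ converges to the expanding eigendirection $\RR e$.

This direction has irrational slope, and so the segments $f^n(\gamma)$ become dense in $\TT^2$. At each point of $f^n(\gamma)$, the derivative maps $\RR w_n$ to $\RR w_{n+1}$. By continuity, $Df(y)$ preserves $\RR e$ for every $y\in\TT^2$. Let $\pi$ be a linear functional with kernel $\RR e$. The periodic function $\pi\circ p$ has zero derivative along $e$, and so it is constant. Thus $\pi\circ Df(y)=\pi\circ M=\pm\sigma^{-1}\pi$. Together with $|\det Df|=1$, this gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_B}, case \textup{(a)}]
As $\lambda_2=-\lambda_1$ and $\lambda_2^\vep=-\lambda_1^\vep$, only the top exponent matters. Under alternative (i), convergence follows from Proposition~\ref{p_realized}, Lemma~\ref{l_escape} and Theorem~\ref{t_criterion}. Alternative (ii) cannot occur for flows, because their time-one maps are homotopic to the identity. For maps, (ii) implies that any product of $n$ matrices $Df(x_j)$ has norm comparable to $\sigma^n$. Then $\lambda_1^\vep=\log\sigma=\lambda_1$ for every $\vep$.
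\end{proof}

This completes the proofs of Theorems~\ref{t_A} and~\ref{t_B}.

\end{document}
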